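\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Po}{\mathcal{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Hydrodynamic limit for mKdV and the NLS hierarchy]{Hydrodynamic limit for complex valued mKdV and the defocusing NLS hierarchy}
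\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the defocusing cubic NLS, the complex valued mKdV equation and the other flows of their hierarchy on the Euler scale. We prove that the conserved densities obey a closed limiting evolution, for all times and for arbitrary data of bounded mass on the line. No local equilibrium is assumed. For NLS and mKdV with bounded energy, on the line or on the circle, we show that the limit solves the equations of generalized hydrodynamics. We deduce a law of large numbers for locally stationary random data, the semiclassical limit for arbitrary $L^2$ amplitudes, and the zero dispersion limit of periodic KdV for every bounded initial datum.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The results in a nutshell}

The defocusing cubic nonlinear Schr\"odinger equation (NLS) and the complex valued modified Korteweg--de Vries equation (mKdV),
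\begin{equation}\label{micro}
i\p_tu+\p_x^2u=2|u|^2u,\qquad \p_tu+\p_x^3u=6|u|^2\p_xu,
\end{equation}
belong to one integrable hierarchy \cite{FT}. They share the conservation laws
\begin{equation}\label{En}
E_n(u)=\int\bar u\,w_n\,dx,\qquad w_1=u,\qquad w_{n+1}=-i\p_xw_n+\bar u\sum_{l=1}^{n-1}w_lw_{n-l}.
\end{equation}
We label the flows of the hierarchy by their dispersion relation. To a real polynomial $p$ corresponds the flow whose linearization is $i\p_tu=p(-i\p_x)u$. Thus NLS has $p(k)=k^2$ and mKdV has $p(k)=-k^3$.

Following Zhidkov \cite{Zh}, Kenig, Nahmod, Pavlovi\'c, Staffilani and Visciglia \cite{KNPSV} attached to each of $E_5,E_7,\dots$ an invariant measure for the periodic complex valued mKdV. The measure attached to $E_3$ is treated in \cite{LPSV}, for a renormalized equation. These equations therefore have a large supply of statistical equilibria. The next question of statistical mechanics concerns states that are \emph{not} in equilibrium. If the conserved densities vary on a long length scale $1/\ep$, do they satisfy a closed equation on times of order $1/\ep$?

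We replace $u$ by $u^\ep(t,x)=u(t/\ep,x/\ep)$, so that \eqref{micro} becomes
\begin{equation}\label{macro}
i\ep\p_tu^\ep+\ep^2\p_x^2u^\ep=2|u^\ep|^2u^\ep,\qquad
\p_tu^\ep+\ep^2\p_x^3u^\ep=6|u^\ep|^2\p_xu^\ep ,
\end{equation}
and we rescale the other flows in the same way. The physical theory called \emph{generalized hydrodynamics} predicts that the state is described, as $\ep\to0$, by a density $\rho(t,x,k)\ge0$ of waves with spectral parameter $k\in\R$, and that
\begin{equation}\label{GHD}
\p_t\rho+\p_x(v\rho)=0,\qquad
v(k)=p'(k)+2\,\mathrm{p.v.}\!\int_\R\frac{v(l)-v(k)}{(k-l)^2}\,\rho(l)\,dl .
\end{equation}
We prove this prediction. There are two results.
\begin{enumerate}[(i)]
\item For \emph{every} family of solutions with natural bounds, the limit of the conserved densities at time $0$ determines their limit at all times. Under an energy bound the limit solves \eqref{GHD}.
\item For slowly modulated stationary random data the initial limit exists almost surely and is not random. This gives the hydrodynamic limit in its usual probabilistic form.
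\end{enumerate}

\subsection{The deterministic result}

Let $X$ be $\R$ or $\T=\R/2\pi\Z$, and write $z=k+i\eta$. For $u\in L^2(X)$ and $\eta>0$ the Riccati equation
\begin{equation}\label{ric}
\ep\p_xs=u+izs-\bar us^2
\end{equation}
has a unique solution on $\R$ with $\sup|s|<1$ (Lemma \ref{lem:ric}). We set
\[
r[u](x;z)=\bar u(x)\,s(x;z).
\]
This is the generating function of the conserved densities. For smooth $u$ it has the expansion $i\sum_nz^{-n}\bar uw_n$ as $z\to i\infty$, with $\ep\p_x$ in place of $\p_x$ in \eqref{En}. For a function $f$ on $\R$ we write
\[
\Po f(z)=\int_\R\frac{\eta}{|l-z|^2}f(l)\,dl ,
\]
which is $\pi$ times its Poisson integral.

\begin{mydef}
A family $u^\ep$, bounded in $L^2(X)$, has the \emph{profile} $\rho\in L^1(X\times\R)$, $\rho\geq0$, if for every $z\in\C_+$
\[
\Re r[u^\ep](x;z)\longrightarrow\Po\rho(x,\cdot)(z)\quad\text{in }\mathcal D'(X)\text{ as }\ep\to0 .
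\]
\end{mydef}

Every bounded family has a profile along a subsequence (Lemma \ref{lem:prof}). Formally, $\int k^{n-1}\rho\,dk$ is the weak limit of the density of $E_n$.

We consider solutions $u^\ep$ of the rescaled flow with data $u_0^\ep$, $0<\ep\le1$, under one of two hypotheses.
\begin{enumerate}[(H1)]
\item $X=\R$, $p$ is any real polynomial, and $\sup_\ep\|u_0^\ep\|_{L^2}<\infty$.
\item $X=\R$ or $\T$, $\deg p\le3$, and
\begin{equation}\label{energy}
\sup_\ep\int_X\big(|u_0^\ep|^2+|\ep\p_xu_0^\ep|^2+|u_0^\ep|^4\big)\,dx<\infty .
\end{equation}
\end{enumerate}
A \emph{smooth solution} is one in $C^\infty(\R;\mathcal S(\R))$ or in $C^\infty(\R\times\T)$. A \emph{solution} is a limit of smooth solutions, locally uniformly in time, in $L^2$ under (H1) and in $H^1$ under (H2). For the equations \eqref{macro}, every datum in $L^2(\R)$, $H^1(\R)$ or $H^1(\T)$ gives a unique such solution; see \cite{Ts,HKV} for the line and \cite{B93,Ch} for the circle.

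Two more terms are needed. The data are \emph{tame} if for every $\delta>0$ there is a family $\tilde u_0^\ep$ satisfying \eqref{energy} with $\limsup_{\ep\to0}\|u_0^\ep-\tilde u_0^\ep\|_{L^2}\le\delta$. A real harmonic function $f$ on $\C_+$ is \emph{admissible} if $|f(k+i|\eta|)|$ coincides almost everywhere with a subharmonic function on the whole plane.

\begin{thm}\label{main}
Assume \emph{(H1)} or \emph{(H2)}, and let $u_0^\ep$ have the profile $\rho_0$. Set
\[
H_0(y;z)=y\eta+2\int_0^y\Po\rho_0(x,\cdot)(z)\,dx,\qquad y\in\R .
\]
\begin{enumerate}[(i)]
\item For each $(t,x)\in\R^2$ there is exactly one harmonic function $h=H(t,x;\cdot)$ on $\C_+$ such that
\begin{enumerate}[(a)]
\item $h-H_0(y;\cdot)$ is admissible for every $y\in\R$;
\item $|h(z)|\le C(1+|z|)^N$ for some $C,N$, and $h(z)-\Im\big(xz-tp(z)\big)\to0$ as $z\to\infty$ nontangentially.
\end{enumerate}
\item For every $t\in\R$ the family $u^\ep(t)$ has a profile $\rho(t)$, given by
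\[
\p_xH(t,x;z)=\eta+2\Po\rho(t,x,\cdot)(z).
\]
In particular $\rho(t)$ depends only on $\rho_0$, $p$ and $t$.
\item If the data are tame, then $|u^\ep(t)|^2\to\int_\R\rho(t,\cdot,k)\,dk$ in $\mathcal D'(X)$ for every $t$.
\end{enumerate}
\end{thm}

Part (i) is an integrated form of \eqref{GHD}. The differential form is the following.

\begin{thm}\label{eos}
Assume \emph{(H2)}, and let $\rho$ be as in Theorem \ref{main}. There is a measurable function $v(t,x,k)$ such that $v\rho$ is locally integrable and
\[
\p_t\rho+\p_x(v\rho)=0\quad\text{in }\mathcal D'(\R\times X\times\R).
\]
For almost every $(t,x)$, the current $v\rho(t,x,\cdot)$ is determined by $\rho(t,x,\cdot)$ and $p$. It satisfies the second equation of \eqref{GHD} in the weak form
\begin{equation}\label{weak}
\int_\R\varphi\,(v-p')\,\rho\,dk=\iint_{\R^2}\frac{(\varphi(k)-\varphi(l))(v(l)-v(k))}{(k-l)^2}\,\rho(k)\rho(l)\,dk\,dl
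\end{equation}
for all $\varphi\in C_c^\infty(\R)$, and the integrals converge absolutely.
\end{thm}

The scaling \eqref{macro} is also the semiclassical one, so we obtain small dispersion limits with no condition on the shape of the data.

\begin{cor}\label{semi}
\begin{enumerate}[(i)]
\item Let $A\in L^2(\R)$, and let $S$ be real with $S'\in L^2_\loc(\R)$. Let $u^\ep$ solve either equation in \eqref{macro} with $u_0^\ep=Ae^{iS/\ep}$. Then $|u^\ep(t)|^2\to\int\rho(t,\cdot,k)\,dk$ in $\mathcal D'(\R)$ for every $t$, where $\rho$ is given by Theorem \ref{main} with
\begin{equation}\label{wkb}
\rho_0(x,k)=\frac1{2\pi}\sqrt{\big(4|A(x)|^2-(k-S'(x))^2\big)_+}\,.
\end{equation}
\item Let $q_0\in L^\infty(\T)$ be real, and let $q^\ep$ solve $\p_tq+\ep^2\p_x^3q=6q\p_xq$ with datum $q_0$. Then $q^\ep(t)$ converges weakly in $L^2(\T)$ for every $t$. If $q_0+c\ge1$, the limit is $\int\rho(t,x-6ct,k)\,dk-c$, where $\rho$ corresponds to $p=-k^3$ and to \eqref{wkb} with $A=\sqrt{q_0+c}$ and $S=0$.
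\end{enumerate}
\end{cor}

\begin{remark}\label{hodo}
We explain the meaning of condition (a). Let $\phi$ be the boundary value of $H(t,x;\cdot)$ on $\R$, and let $\nu$ be its normal derivative. Formally $\nu=x-tp'(k)-|\p_k|\phi$. By Lemma \ref{lem:pot}, condition (a) implies that for each $k$ the pair $(\phi,\nu)$ lies on the monotone curve traced by the same pair at $t=0$, as $y$ varies. If that curve is a graph $\nu=F(k,\phi)$, then
\[
|\p_k|\phi+F(k,\phi)=x-tp'(k).
\]
In this equation $t$ and $x$ are only parameters.
\end{remark}

The small dispersion limit past the breaking time goes back to Lax and Levermore \cite{LL} for KdV. It was extended to periodic data by Venakides \cite{Ve} and to the defocusing NLS hierarchy by Jin, Levermore and McLaughlin \cite{JLM}; see also \cite{DVZ}. These works rely on WKB asymptotics of the spectral data, and assume smooth data of a prescribed shape, typically a single well. General smooth data can be treated up to the breaking time \cite{Gr}. For the Benjamin--Ono equation, G\'erard \cite{Ge} obtained the limit for all data in $L^2\cap L^\infty$ from an explicit solution formula. We know of no earlier result of the generality of Corollary \ref{semi} for NLS, mKdV or KdV.

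Our proof does not use inverse scattering. It starts from the transfer matrix of the Lax pair between two points $P_1,P_2$ of space-time, which is entire in $z$. The logarithm of its norm is therefore subharmonic, and after rescaling it converges off the real axis to $|H(P_1;z)-H(P_2;z)|$. This gives condition (a). The main step is a comparison principle showing that (a) and (b) leave no freedom.

Several ingredients have known antecedents. The use of subharmonicity for Lyapunov exponents is classical \cite{CS}. The conservation law for the quasimomentum is the form of the Whitham equations found in \cite{FFM}. A height function equation of the kind in Remark \ref{hodo} was used by H\"ubner and Doyon \cite{HD} to solve the hydrodynamic equations themselves. Kuijlaars and Tovbis \cite{KT} studied the equation for the velocity of a soliton gas by potential theory.

\subsection{The probabilistic result}

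Equations of the type \eqref{GHD} were proposed for soliton gases by Zakharov \cite{Za} and El \cite{El}, and for integrable many-body systems in \cite{CDY,BCDF}. See \cite{DBDM} for the defocusing NLS and \cite{Sp} for an overview. They have been derived rigorously for hard rods \cite{BDS} and for the box-ball system \cite{CrS}. For the Toda lattice in thermal equilibrium, the effective velocities and the fluctuations were obtained in \cite{Ag,AN}. For dispersive equations in large volume, the rigorous statistical mechanics has concentrated on equilibrium: invariance of measures \cite{B00,FKV}, and recently mixing for KdV with white noise data \cite{ZL}. As far as we know, the following is the first derivation of generalized hydrodynamics from a nonlinear PDE with data in local equilibrium.

Let $\xi$ be a measurable, stationary, ergodic process on $\R$ with values in $\C^m$ and $\E|\xi(0)|^2<\infty$. For $a\in\C^m$ let $\gamma_a(z)$ be the Lyapunov exponent of the system
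\[
\p_x\psi=\begin{pmatrix}iz/2&a\cdot\xi\\ \overline{a\cdot\xi}&-iz/2\end{pmatrix}\psi .
\]

\begin{thm}\label{prob}
Let $A\in L^2(\R;\C^m)$, and let $S$ be real with $S'\in L^2_\loc(\R)$. Assume that $\xi$ is bounded, or that $A$ is bounded and compactly supported. Set
\[
u_0^\ep(x)=e^{iS(x)/\ep}\,A(x)\cdot\xi(x/\ep).
\]
Then, almost surely, this family is bounded in $L^2(\R)$, is tame, and has the profile
\[
\rho_0(x,k)=\frac1\pi\,\gamma_{A(x)}\big(k-S'(x)\big).
\]
Hence, for both equations in \eqref{macro}, all conclusions of Theorem \ref{main} hold almost surely, with a limit $\rho$ that is not random. If moreover $A$ and $S$ are Lipschitz, $A$ has compact support, and $\xi$ has $H^1_\loc$ paths with $\E(|\xi'|^2+|\xi|^4)<\infty$, then Theorem \ref{eos} applies as well.
\end{thm}

We add three comments on these results.
\begin{enumerate}
\item The components of $\xi$ may be the Gaussian fields with spectral densities $(1+k^{2n})^{-1}$, which are the analogues on the line of the reference measures of \cite{KNPSV}. They may also be independent samples of NLS Gibbs measures at different temperatures. Taking indicator functions for the components of $A$ then puts different thermal states in contact.
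\item Theorem \ref{main} can be restarted from any time, forwards or backwards. So the limiting evolution is a one-parameter group, and no information is lost at the breaking time.
\item We prove convergence of the conserved densities, without a rate, and make no claim about local statistics. Uniqueness is proved for the formulation in Theorem \ref{main}(i), not among all distributional solutions of \eqref{GHD}. The defocusing sign is essential for our argument.
\end{enumerate}

\subsection{Organization of the paper}

Section \ref{sec:lax} contains the estimates at fixed $\ep$. In Section \ref{sec:pot} we establish the comparison principle and prove Theorem \ref{main}. Theorem \ref{eos} is proved in Section \ref{sec:eos}. Section \ref{sec:prob} contains the proofs of Theorem \ref{prob} and Corollary \ref{semi}.

\subsection{Notation}
\begin{itemize}
\item $\C_+=\{\eta>0\}$. A limit $z\to\infty$ is \emph{nontangential} if it holds in each sector $\{\eta\ge\delta|z|\}$, $\delta>0$.
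\item $D=\ep\p_x$, and $\kappa_\eta(x)=\ep^{-1}e^{-\eta x/\ep}\mathbf 1_{x>0}$. The kernel $\kappa_\eta$ inverts $D+\eta$ and has integral $1/\eta$.
\item $\|\cdot\|_q$ is the norm of $L^q(X)$. For matrices, $\|\cdot\|$ is the operator norm.
\item $\sigma_1=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $\sigma_3=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$.
\item $f_\pm=\max(\pm f,0)$. The operators $\nabla$ and $\Delta$ act on the variable $z$.
\item Constants $C$ never depend on $\ep$.
\end{itemize}

\section{The Riccati equation and the transfer matrix}\label{sec:lax}

\subsection{The Riccati equation}

\begin{lemma}\label{lem:ric}
Let $u\in L^2(X)$ and $\eta>0$. Then \eqref{ric} has a unique solution on $\R$ with $\sup|s|<1$. It is holomorphic in $z$, and periodic if $u$ is. With $\Lambda=-\log(1-|s|^2)$ and $r=r[u]$ we have $|r|\le|u|$ and
\begin{gather}
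2\Re r=D\Lambda+2\eta(e^\Lambda-1),\label{pos}\\
\|s\|_q\le\frac{\|u\|_q}{\eta},\qquad \|r\|_1\le\frac{\|u\|_2^2}{\eta},\qquad \int_X(e^\Lambda-1)\,dx\le\frac{\|u\|_2^2}{\eta^2},\label{Lq}\\
\ep\|\Lambda\|_\infty\le2\sqrt{\ep/\eta}\,\|u\|_2\quad\text{if }\eta\ge\ep.\label{Lam}
\end{gather}
\end{lemma}

\begin{proof}
Any solution with $|s|<1$ on an interval satisfies
\[
D|s|^2=2(1-|s|^2)\Re(\bar us)-2\eta|s|^2 .
\]
This gives \eqref{pos}, and also
\begin{equation}\label{ineq}
(D+2\eta)\Lambda\le2|u|,\qquad (D+\eta)|s|\le|u| .
\end{equation}
Hence the solution with $s(x_0)=0$ exists for all $x\ge x_0$, with $\Lambda$ bounded independently of $x_0$.

For two solutions $s,\tilde s$ we have $D\log|s-\tilde s|=-\eta-\Re\big(\bar u(s+\tilde s)\big)$. By \eqref{pos},
\begin{equation}\label{contr}
x\mapsto e^{\eta x/\ep}\,|s-\tilde s|\,e^{(\Lambda+\tilde\Lambda)/2}\quad\text{is nonincreasing.}
\end{equation}
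Letting $x_0\to-\infty$ gives existence and holomorphy. Uniqueness follows from \eqref{contr}, and periodicity from uniqueness.

By \eqref{ineq}, $|s|\le\kappa_\eta*|u|$ and $\Lambda\le2\kappa_{2\eta}*|u|$. The first bound gives the first two estimates in \eqref{Lq}. The second gives \eqref{Lam} by the Cauchy--Schwarz inequality, applied period by period if $X=\T$. It also shows that $\Lambda\to0$ at $\pm\infty$ if $X=\R$. Integrating \eqref{pos} over $X$ gives the last estimate in \eqref{Lq}.
\end{proof}

\begin{lemma}\label{lem:prof}
Let $u^\ep$ be bounded in $L^2(X)$. If $\Re r[u^\ep](\cdot;z)$ converges in $\mathcal D'$ for every $z\in\C_+$, then $u^\ep$ has a profile. This is always the case along a subsequence.
\end{lemma}

\begin{proof}
For a test function $\varphi\geq0$, the functions $z\mapsto\int\varphi\Re r[u^\ep]\,dx$ are harmonic and uniformly bounded, because $|r|\le|u|$. A diagonal argument gives the last assertion.

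Let $F_\varphi$ be the limit of these functions, and let $b\in L^2$ be a weak limit point of $|u^\ep|$. By \eqref{pos}--\eqref{Lam},
\[
0\le F_\varphi(z)\le\min\Big(\int\varphi b\,dx,\ \frac{C\|\varphi\|_\infty}{\eta}\Big).
\]
So $F_\varphi=\Po\rho_\varphi$, where $0\le\pi\rho_\varphi\le\int\varphi b$ and $\int\rho_\varphi\,dk\le C\|\varphi\|_\infty$. The map $\varphi\mapsto\rho_\varphi$ is additive. Therefore $\rho_\varphi=\int\varphi\rho\,dx$ for some $\rho\in L^1(X\times\R)$ with $0\le\pi\rho(x,k)\le b(x)$.
\end{proof}

We next show that $r[u]$ depends on $u$ locally and continuously, uniformly in $\ep$. For real $\theta\in L^1_\loc$ let
\[
r[u,\theta]=r\big[e^{i\ep^{-1}\int_0^x\theta}u\big].
\]
Equivalently $r[u,\theta]=\bar us$, where $s$ solves \eqref{ric} with $z$ replaced by $z-\theta(x)$. The bounds of Lemma \ref{lem:ric} are unaffected by $\theta$.

\begin{lemma}\label{lem:stab}
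Fix $z\in\C_+$, a bounded interval $I$, and $M,\delta>0$. There is $\delta'>0$ with the following property. Let each of $u,\tilde u$ have norm at most $M$ in $L^2(\R)$ or in $L^2(\T)$. If $\ep\le\delta'$ and $\|u-\tilde u\|_{L^1(I)}+\|\theta-\tilde\theta\|_{L^1(I)}\le\delta'$, then
\[
\|r[u,\theta]-r[\tilde u,\tilde\theta]\|_{L^1(I)}\le\delta .
\]
\end{lemma}

\begin{proof}
Let $s^\ell(x)$ be the value at $x$ of the solution of the Riccati equation that vanishes at $x-\ep\ell$. By \eqref{contr},
\[
|s-s^\ell|(x)\le e^{-\eta\ell}(e^\Lambda-1)^{1/2}(x-\ep\ell).
\]
So, by \eqref{Lq}, we can fix $\ell$ so that $s-s^\ell$ and $\tilde s-\tilde s^\ell$ are as small as we like in $L^2(I)$.

Since all solutions involved are bounded by $1$, Gronwall's inequality gives $|s^\ell-\tilde s^\ell|\le2B_1e^{2B_2}$, where
\[
B_1(x)=\frac1\ep\int_{x-\ep\ell}^x\big(|u-\tilde u|+|\theta-\tilde\theta|\big),\qquad B_2(x)=\frac1\ep\int_{x-\ep\ell}^x|\tilde u| .
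\]
Remove from $I$ an initial segment of length $\ep\ell$. On the rest, $\int B_1\le\ell\delta'$ and $\int B_2\le C\ell$. By Chebyshev's inequality, $s^\ell-\tilde s^\ell$ is small in measure on $I$ if $\delta'$ is small. Being bounded, it is then small in $L^2(I)$. We conclude from $|r-\tilde r|\le|u-\tilde u|+|\tilde u||s-\tilde s|$.
\end{proof}

\begin{remark}\label{smooth}
Given solutions $u^\ep$, choose smooth solutions within distance $\ep$ of them for $|t|\le1/\ep$. The distance is taken in $L^2$ under (H1) and in $H^1$ under (H2). By Lemma \ref{lem:stab}, this changes neither the hypotheses nor the conclusions of Theorems \ref{main} and \ref{eos}. From now on we assume that the $u^\ep$ are smooth. The mass and the energy are conserved, so the bound in (H1) or (H2) holds at all times.
\end{remark}

\subsection{Estimates for the transfer matrix}

We use the following classical facts \cite[Part I]{FT}. The flow with dispersion relation $p$ is the compatibility condition of the system
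\begin{equation}\label{lax}
\ep\p_x\psi=U\psi,\qquad \ep\p_t\psi=V_p\psi,\qquad U=\begin{pmatrix}iz/2&u\\ \bar u&-iz/2\end{pmatrix}.
\end{equation}
The matrix $V_p$ is traceless, linear in $p$, and polynomial in $z$, $u$, $\bar u$ and their $D$-derivatives. It equals $-\frac i2p(z)\sigma_3$ when $u=0$. Both matrices have the symmetry $V(\bar z)=\sigma_1\overline{V(z)}\sigma_1$. The first few are $V_1=-\frac i2\sigma_3$, $V_k=-U$, and
\begin{align*}
V_{k^2}&=zV_k+i\begin{pmatrix}-|u|^2&Du\\-D\bar u&|u|^2\end{pmatrix},\\
V_{k^3}&=zV_{k^2}+\begin{pmatrix}uD\bar u-\bar uDu&D^2u-2|u|^2u\\ D^2\bar u-2|u|^2\bar u&\bar uDu-uD\bar u\end{pmatrix}.
\end{align*}

Fix $z\in\C_+$. At each time the first equation in \eqref{lax} has the solution
\[
\binom s1\exp\Big(\frac1\ep\int_0^x\big(r-\tfrac{iz}2\big)\Big).
\]
It decays at $-\infty$ by \eqref{pos}. Since Wronskians are constant, it is the only such solution up to a factor. The matrix $V_p$ is bounded in $x$, locally uniformly in $t$, so the time evolution preserves decay at $-\infty$. Hence \eqref{lax} has a joint solution of the form $\psi^-=(s,1)^{\mathsf T}\psi_2$, with $\psi_2(0,0)=1$.

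We define $H^\ep(t,x;z)=2\ep\log|\psi_2|$. It is harmonic in $z$, vanishes at $(t,x)=(0,0)$, and satisfies
\begin{equation}\label{dH}
\p_xH^\ep=\eta+2\Re r,\qquad \p_tH^\ep=-\Im p(z)-2\Re j ,
\end{equation}
where
\[
j=\tfrac i2p(z)-(V_p)_{22}-(V_p)_{21}s .
\]
The current $j$ tends to $0$ as $x\to\pm\infty$ if $X=\R$, and it is periodic if $X=\T$. In both cases $\int_X\Re r\,dx$ is conserved.

For two points $P_1,P_2\in\R^2$, let $T(P_1,P_2;z)\in SL_2(\C)$ be the matrix that maps $\psi(P_2)$ to $\psi(P_1)$ for every joint solution $\psi$ of \eqref{lax}. It is entire in $z$. Therefore
\[
w^\ep(P_1,P_2;z)=2\ep\log\|T(P_1,P_2;z)\|
\]
is a nonnegative subharmonic function on $\C$. By the symmetry above it is even in $\eta$. The next proposition contains all that Theorem \ref{main}(i)--(ii) needs from the dynamics.

\begin{prop}\label{prop:T}
Assume \emph{(H1)} or \emph{(H2)}, and let $N=\max(1,\deg p)$. For $(t,x)$, $P_1$, $P_2$ in a bounded set,
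\begin{align}
\big|H^\ep(t,x;z)-\Im(xz-tp(z))\big|&\le C|z|/\eta^2,&&\eta\ge1,\label{asym}\\
\Big|w^\ep(P_1,P_2;z)-|H^\ep(P_1;z)-H^\ep(P_2;z)|\Big|&\le C\big(\ep+\sqrt{\ep/\eta}\big),&&\eta\ge\ep,\label{key}\\
w^\ep(P_1,P_2;z)&\le C(1+|z|)^N,&&z\in\C.\label{growth}
\end{align}
\end{prop}

On the circle we first need to estimate the current.

\begin{lemma}\label{lem:cur}
Assume \emph{(H2)}. Then $j=\tilde j+D\hat j$, where $\hat j$ is bounded in $L^1_\loc$ for each $z$, and $\tilde j$ is holomorphic in $z$. Uniformly in time,
\[
\|\tilde j\|_1\le C|z|/\eta^2\quad(\eta\ge1),\qquad |\tilde j|\le(1+|z|)\,b^\ep\quad(\eta>0),
\]
where $b^\ep=C\big(|u|+|u|^3+(1+|u|)|Du|\big)$ is bounded in $L^{4/3}_\loc$. If $\deg p\le2$, then $|\tilde j|\le b^\ep$.
\end{lemma}

\begin{proof}
By linearity it suffices to treat $p=k^n$, with current $j_n$. We have $j_0=0$, $j_1=r$, and
\[
j_2=zr-i|u|^2+isD\bar u,\qquad j_3=zj_2+uD\bar u-\bar uDu-(D^2\bar u-2|u|^2\bar u)s .
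\]
Substituting $zs=iu-iDs-i\bar us^2$, which is \eqref{ric}, we find
\begin{align*}
j_2&=2isD\bar u-ir^2-iDr,\\
j_3&=3D\bar u\,Ds+2rs\,D\bar u-izr^2+2|u|^2r-D\big(|u|^2+sD\bar u+izr\big).
\end{align*}
In each formula the last term is $D\hat j$. The pointwise bounds follow from $|s|\le1$ and $|Ds|\le2|u|+|z||s|$.

By \eqref{Lq} we have $\|s\|_2\le C/\eta$ and $\|r\|_2\le\|u\|_4\|s\|_4\le C/\eta$. Differentiating \eqref{ric} gives
\[
(D-iz)Ds=Du-s^2D\bar u-2rDs .
\]
Since $|rDs|\le2|u|^2+|z||r|$, it follows that
\[
\eta\|Ds\|_2\le2\|Du\|_2+4\|u\|_4^2+2|z|\|r\|_2\le C|z|/\eta .
\]
The $L^1$ bound now follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:T}]
If $X=\R$, then \eqref{dH} gives
\[
H^\ep(t,x;z)=\Im(xz-tp(z))+2\int_{-\infty}^x\Re r(t)-2\int_{-\infty}^0\Re r(0),
\]
and \eqref{asym} follows from \eqref{Lq}. If $X=\T$, consider the periodic function
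\[
x\mapsto H^\ep(t,x;z)-H^\ep(0,x;z)+t\Im p(z).
\]
Its oscillation is at most $C/\eta$, by \eqref{dH} and \eqref{Lq}. Its mean is at most $C|z|/\eta^2$ in absolute value, by \eqref{dH} and Lemma \ref{lem:cur}. Since $|H^\ep(0,x;z)-x\eta|\le C/\eta$, we again obtain \eqref{asym}.

To prove \eqref{key}, apply Lemma \ref{lem:ric} to the potential $-\bar u(-x)$. As above, this gives a joint solution $\psi^+=(1,\tilde s)^{\mathsf T}\psi_1$ that decays at $+\infty$, with $|\tilde s|<1$. Normalize it so that $\det(\psi^+,\psi^-)=1$. Then
\[
(\psi^+,\psi^-)=B\begin{pmatrix}\psi_2^{-1}&0\\0&\psi_2\end{pmatrix},\qquad
B=\begin{pmatrix}(1-s\tilde s)^{-1}&s\\ \tilde s(1-s\tilde s)^{-1}&1\end{pmatrix}.
\]
Here $\det B=1$, so $\|B^{-1}\|=\|B\|\le C/(1-|s|)\le Ce^\Lambda$. With $\zeta=\psi_2(P_1)/\psi_2(P_2)$ we have
\[
T(P_1,P_2)=B(P_1)\begin{pmatrix}\zeta^{-1}&0\\0&\zeta\end{pmatrix}B(P_2)^{-1}.
\]
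Therefore $\log\|T\|$ differs from $\big|\log|\zeta|\big|$ by at most $C+\Lambda(P_1)+\Lambda(P_2)$. Now \eqref{key} follows from \eqref{Lam}.

For $|\eta|\ge1$, the bound \eqref{growth} follows from \eqref{asym} and \eqref{key}. For fixed $\ep$, Gronwall's inequality shows that $w^\ep$ grows at most polynomially in $z$. By the Phragm\'en--Lindel\"of principle, $w^\ep$ is bounded in the strip $|\eta|<1$ by the Poisson integral of its boundary values. The Poisson kernel of the strip decays exponentially, so \eqref{growth} holds there too.
\end{proof}

\begin{remark}\label{space}
If $P_1$ and $P_2$ have the same time coordinate, the proof of \eqref{key} uses only the first equation in \eqref{lax}. It then applies to any family of potentials bounded in $L^2$.
\end{remark}

\section{A comparison principle and proof of Theorem \ref{main}}\label{sec:pot}

\subsection{Admissible functions}

We refer to \cite{Ra} for the basic properties of subharmonic functions. Let $\A$ be the space of functions on $\C$ that are even in $\eta$, harmonic off $\R$, and differences of two locally bounded subharmonic functions.

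A locally bounded subharmonic function belongs to $H^1_\loc$, by Caccioppoli's inequality. Every point is a Lebesgue point for it, by upper semicontinuity and the submean inequality. Both properties pass to $f\in\A$. In particular $f$ is determined by its restriction to $\C_+$. By the mean value property, $f(k+i\eta)\to f(k)$ as $\eta\to0$, for every $k\in\R$. Finally, $\Delta f$ is a signed Radon measure carried by $\R$.

For $f,g\in\A$, a Lipschitz function $\tau$, and $\varphi\in C_c^\infty(\C)$, we have
\begin{equation}\label{ibp}
\int\varphi\,\tau(g)\,d\Delta f=-\int\nabla f\cdot\nabla\big(\varphi\,\tau(g)\big).
\end{equation}
Indeed, this holds when $g$ is replaced by its mollifications. These converge to $g$ in $H^1_\loc$, and also at every point while remaining locally bounded.

\begin{lemma}\label{lem:pot}
\begin{enumerate}[(i)]
\item If $f\in\A$ and $\Delta f\ge0$ on the set $\{f>0\}$, then $f_+$ is subharmonic.
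\item An admissible function $f$ extends to an element of $\A$. This extension satisfies $f\Delta f\ge0$, and $f_+$, $f_-$ are subharmonic.
\item Let $w\ge0$ be subharmonic on $\C$, even in $\eta$, and polynomially bounded. If $w\to0$ as $z\to\infty$ nontangentially, then $w=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tau_\delta(a)=\min(a_+/\delta,1)$. Suppose that $f\in H^1_\loc$ satisfies
\begin{equation}\label{test}
\int\nabla f\cdot\nabla\big(\varphi\,\tau_\delta(f)\big)\le0\qquad\text{for all }\delta>0,\ 0\le\varphi\in C_c^\infty(\C).
\end{equation}
The term $\varphi\,\tau_\delta'(f)|\nabla f|^2$ is nonnegative. Dropping it and letting $\delta\to0$ gives $\int\nabla f_+\cdot\nabla\varphi\le0$. So $f_+$ equals a subharmonic function almost everywhere. If $f\in\A$, the equality holds everywhere, since all points are Lebesgue points.

(i) The hypothesis and \eqref{ibp} give \eqref{test}.

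(ii) Let $w$ be the subharmonic extension of $|f|$. It is nonnegative, hence locally bounded and in $H^1_\loc$. As $|\nabla f|=|\nabla w|$ almost everywhere in $\C_+$, the even extension of $f$ belongs to $H^1_\loc(\C)$. The gradient of $\varphi\,\tau_\delta(f)$ vanishes almost everywhere outside $\{f>0\}$, and $\nabla f=\nabla w$ on that set. So \eqref{test} follows from the subharmonicity of $w$. The same holds for $-f$. Thus $f=f_+-f_-$ extends to an element of $\A$. Now \eqref{test} and \eqref{ibp} show that $\pm\Delta f\ge0$ on $\{\pm f>0\}$.

(iii) Apply the Phragm\'en--Lindel\"of principle in two narrow sectors around the real axis. It shows that $w$ is bounded on $\C$. Hence $w$ is constant, and the constant is $0$.
\end{proof}

\begin{prop}[Comparison]\label{prop:comp}
Let $g_y$, $y\in\R$, be harmonic functions on $\C_+$, with $g_0=0$ and $y\mapsto g_y(z)$ continuous for each $z\in\C_+$. Assume that for $y'>y$ the function $g_{y'}-g_y$ is admissible and at least $(y'-y)\eta$. Let $h,\tilde h$ be such that $h-g_y$ and $\tilde h-g_y$ are admissible for every $y$. Then:
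\begin{enumerate}[(i)]
\item $\inf_yg_y(k)\le h(k)\le\sup_yg_y(k)$ for every $k\in\R$;
\item if $h-\tilde h$ is polynomially bounded and tends to $0$ as $z\to\infty$ nontangentially, then $h=\tilde h$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lem:pot}(ii), all the functions involved extend to elements of $\A$. We use the following observation. If nonnegative subharmonic functions decrease to $0$ off $\R$, then they decrease to $0$ everywhere. This is a consequence of the submean inequality on discs.

The functions $g_{y'}-g_y$, $y'>y$, are nonnegative and subharmonic. By the observation, $y\mapsto g_y(k)$ is continuous and nondecreasing for real $k$ as well. Next, $(h-g_y)_+$ is subharmonic. As $y\to\infty$ it decreases to $0$ off $\R$, because $g_y\ge y|\eta|$. The same is true of $(g_y-h)_+$ as $y\to-\infty$. The observation gives (i).

Let $d=h-\tilde h$, and consider the Borel sets
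\[
E_y=\{k\in\R:\ \tilde h(k)<g_y(k)<h(k)\}.
\]
By (i), applied to $h$ and $\tilde h$, and by continuity in $y$,
\[
\{k\in\R:d(k)>0\}=\bigcup_{y\in\mathbb Q}E_y .
\]
On $E_y$ both $h-g_y$ and $g_y-\tilde h$ are positive. So Lemma \ref{lem:pot}(ii) gives
\[
\Delta d=\Delta(h-g_y)+\Delta(g_y-\tilde h)\ge0\quad\text{on }E_y .
\]
Since $\Delta d$ is carried by $\R$, it follows that $\Delta d\ge0$ on $\{d>0\}$. By Lemma \ref{lem:pot}(i), $d_+$ is subharmonic, and by Lemma \ref{lem:pot}(iii) it vanishes. Exchanging $h$ and $\tilde h$ proves (ii).
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\emph{Proof of \emph{(i)} and \emph{(ii)}.} Since $|r|\le|u|$, the convergence in the definition of the profile is weak convergence in $L^2$. So $H^\ep(0,y;z)\to H_0(y;z)$ for all $y$ and $z$.

By \eqref{key} and \eqref{growth} with $P_2=(0,0)$, the harmonic functions $H^\ep(P;\cdot)$ are locally bounded on $\C_+$ as $\ep\to0$, uniformly for $P$ in bounded sets. Suppose that along some sequence $H^\ep(P_1;\cdot)\to h_1$ and $H^\ep(P_2;\cdot)\to h_2$. By \eqref{key} and \eqref{growth}, the subharmonic functions $w^\ep(P_1,P_2;\cdot)$ converge in $L^1_\loc(\C)$ to the even extension of $|h_1-h_2|$. Thus
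\begin{equation}\label{adm}
h_1-h_2\text{ is admissible, and }|h_1-h_2|\le C(1+|z|)^N .
\end{equation}

Taking both points at time $0$, we see that $g_y=H_0(y;\cdot)$ satisfies the hypotheses of Proposition \ref{prop:comp}. That proposition shows that at most one function satisfies (a) and (b). On the other hand, by \eqref{adm} and \eqref{asym}, every limit point of $H^\ep(t,x;\cdot)$ satisfies (a) and (b). This proves (i), and shows that the whole family converges:
\begin{equation}\label{conv}
H^\ep(t,x;z)\longrightarrow H(t,x;z)\qquad\text{for all }t,x\text{ and }z\in\C_+ .
\end{equation}
By \eqref{dH}, $\Re r[u^\ep(t)]$ converges in $\mathcal D'$ to $\frac12(\p_xH-\eta)$. Lemma \ref{lem:prof} now gives (ii).

\medskip
\emph{Proof of \emph{(iii)}.} Take $z=i\eta$. By \eqref{pos},
\begin{equation}\label{defect}
|u|^2-\eta\Re r=\Big(|u-\eta s|^2+\eta^2\big(e^\Lambda-1-|s|^2\big)\Big)+\frac\eta2D\Lambda .
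\end{equation}
The term in large parentheses is nonnegative. Its integral over $X$ equals
\[
d^\ep(\eta)=\int_X\big(|u|^2-\eta\Re r\big)\,dx,
\]
which is conserved. So we may estimate it at $t=0$, where $d^\ep(\eta)\le C\|u-\eta s\|_2$.

Let $\tilde u=\tilde u_0^\ep$ be as in the definition of tame data, with $\|u-\tilde u\|_2\le2\delta$. Since $s=\kappa_\eta*(u-\bar us^2)$ and $\|s\|_4^2\le\|s\|_2\le C/\eta$,
\begin{align*}
\|u-\eta s\|_2&\le\|u-\eta\kappa_\eta*u\|_2+\|us^2\|_2\\
&\le6\delta+\eta^{-1}\|D\tilde u\|_2+\|\tilde u\|_4\|s\|_4\le6\delta+C_\delta\,\eta^{-1/2}
\end{align*}
for $\eta\ge1$. Hence $\limsup_{\ep\to0}d^\ep(\eta)\to0$ as $\eta\to\infty$.

The last term in \eqref{defect} tends to $0$ in $\mathcal D'$, by \eqref{Lam}. So for every $t$ and every test function $\varphi$,
\[
\limsup_{\ep\to0}\Big|\int\varphi|u^\ep(t)|^2dx-\iint\varphi(x)\frac{\eta^2}{k^2+\eta^2}\,\rho(t,x,k)\,dk\,dx\Big|\le\|\varphi\|_\infty\limsup_{\ep\to0}d^\ep(\eta).
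\]
Letting $\eta\to\infty$ completes the proof. \qed

\section{The effective velocity and proof of Theorem \ref{eos}}\label{sec:eos}

Throughout this section we assume (H2).

\subsection{The derivatives of $H$}

Set $G=\p_xH$ and $K=-\p_tH$, in the sense of distributions. We already know that $G=\eta+2\Po\rho$. Write
\[
\tilde G=G-\eta,\qquad \tilde K=K-\Im p(z).
\]

\begin{lemma}\label{lem:tan}
There is $b\in L^{4/3}_\loc(\R^2)$ such that for almost every $(t,x)$ the following hold.
\begin{enumerate}[(i)]
\item $G$ and $K$ are harmonic on $\C_+$, with $0\le\tilde G\le b$ and $|\tilde K|\le(1+|z|)b$. If $\deg p\le2$, then $|\tilde K|\le b$.
\item $\tilde G$ and $\tilde K$ tend to $0$ as $z\to\infty$ nontangentially.
\item $G$ is admissible, and so is $K-cG$ for every $c\in\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{dH}, \eqref{conv} and Lemma \ref{lem:cur}, $\tilde G$ and $\tilde K$ are the weak limits in $L^{4/3}_\loc$ of $2\Re r$ and $2\Re\tilde j$. This gives (i), with $b$ a multiple of a weak limit point of $b^\ep$.

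For $\tilde G$, property (ii) holds because $\rho(t,x,\cdot)\in L^1$. For $\tilde K$, let $Q\subset\R^2$ be bounded. Lemma \ref{lem:cur} gives $\int_Q|\tilde K(t,x;z)|\,dt\,dx\le C|z|/\eta^2$ for $\eta\ge1$. By the mean value property in $z$, for $\delta>0$ and large $n$,
\[
\int_Q\ \sup\big\{|\tilde K(t,x;z)|:\ 2^n\le|z|\le2^{n+1},\ \eta\ge\delta|z|\big\}\,dt\,dx\le C_\delta2^{-n}.
\]
Summing in $n$ proves (ii).

Extend $H$, $G$, $K$ evenly in $\eta$. By (i) they are locally integrable on $\R^2\times\C$. Therefore
\[
\delta^{-1}\big(H(t+\delta,x+c\delta;z)-H(t,x;z)\big)\longrightarrow cG-K\quad\text{in }L^1_\loc(\R^2\times\C)
\]
as $\delta\to0$. The left side is admissible by \eqref{adm}. Hence $\Delta|K-cG|\ge0$ in $\mathcal D'(\R^2\times\C)$. So, for almost every $(t,x)$, the function $K-cG$ is admissible for all rational $c$, and by continuity for all $c$. Difference quotients in $x$ give the claim for $G$.
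\end{proof}

\subsection{Proof of Theorem \ref{eos}}

Fix $(t,x)$ as in Lemma \ref{lem:tan}. Then $G,K\in\A$, and $G(k)=2\pi\rho(k)$ for almost every real $k$. Define the current by
\[
J(k)=\frac{K(k)}{2\pi},\qquad k\in\R .
\]

\medskip
\emph{Step 1: the transport equation.} Apply Proposition \ref{prop:comp} with $g_y=yG$ and $h=K$. Part (i) shows that $J=0$ where $G=0$. So $J=v\rho$, with $v=J/\rho$ where $\rho>0$ and $v=0$ elsewhere. Part (ii) shows that $K$ is the only function with the properties of Lemma \ref{lem:tan} for the given $G$ and $p$. Thus $J$ is determined by $\rho(t,x,\cdot)$ and $p$.

We have $\p_t\tilde G+\p_x\tilde K=0$ for $\eta>0$. Letting $\eta\to0$, by Lemma \ref{lem:tan}(i) and dominated convergence, we obtain $\p_t\rho+\p_xJ=0$.

\medskip
\emph{Step 2: a Poisson representation.} We claim that
\begin{equation}\label{poisK}
\int_\R\frac{|J(k)|}{1+k^2}\,dk<\infty,\qquad \tilde K=2\Po J .
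\end{equation}
If $\deg p\le2$, this holds because $\tilde K$ is bounded.

If $\deg p=3$, choose a sign and a constant $c$ so that $q(z)=\pm(p(z)-cz)$ has $q'\ge0$ on $\R$. Put
\[
f=\pm(K-cG),\qquad \tilde f=\pm(\tilde K-c\tilde G),
\]
so that $f=\tilde f+\Im q(k+i|\eta|)$. The last term vanishes on $\R$, and its Laplacian is the nonnegative measure $2q'(k)\,dk$ on $\R$. On the set $\{k\in\R:\tilde f(k)<0\}$ we have $f<0$. There $\Delta f\le0$ by Lemma \ref{lem:pot}(ii), and hence $\Delta\tilde f\le0$. By parts (i) and (iii) of the same lemma, $\tilde f_-=0$.

So $\tilde f$ is a nonnegative harmonic function on $\C_+$. It is locally bounded up to $\R$, and $\tilde f(i\eta)\to0$ as $\eta\to\infty$. By the Herglotz representation it is the Poisson integral of its boundary values. This proves \eqref{poisK}.

\medskip
\emph{Step 3: the identity $G\Delta K=K\Delta G$.} Let $\alpha$ and $\beta$ be the densities of $\Delta G$ and $\Delta K$ with respect to the measure $|\Delta G|+|\Delta K|$. By Lemmas \ref{lem:tan}(iii) and \ref{lem:pot}(ii), almost everywhere for this measure,
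\[
(K-cG)(\beta-c\alpha)\ge0\qquad\text{for all }c\in\mathbb Q .
\]
The discriminant of this polynomial in $c$ is $(K\alpha-G\beta)^2$, and it must be nonpositive. Hence $G\Delta K=K\Delta G$.

\medskip
\emph{Step 4: the weak form.} Let $\varphi\in C_c^\infty(\R)$, and put $\Phi(z)=\varphi(k)\chi(\eta)$, where $\chi\in C_c^\infty$ is even and equals $1$ near $0$. The field $W=G\nabla K-K\nabla G$ is in $L^2_\loc$ and has zero divergence off $\R$. By \eqref{ibp} and Step 3, $\int_\C W\cdot\nabla\Phi=0$. By symmetry the integral over $\C_+$ vanishes too. Green's formula in $\{\Im z>\eta\}$ then gives
\begin{equation}\label{wron}
\lim_{\eta\to0}\int_\R\varphi\,\big(G\,\p_\eta K-K\,\p_\eta G\big)(k+i\eta)\,dk=0 .
\end{equation}

Let $\rho_\eta$ and $J_\eta$ be the Poisson integrals of $\rho$ and $J$ at height $\eta$. By \eqref{poisK},
\begin{align*}
G&=\eta+2\pi\rho_\eta,& \p_\eta G&=1-2\pi|\p_k|\rho_\eta,\\
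K&=\Im p(z)+2\pi J_\eta,& \p_\eta K&=\Re p'(z)-2\pi|\p_k|J_\eta,
\end{align*}
where $|\p_k|f(k)=\frac1\pi\,\mathrm{p.v.}\int\frac{f(k)-f(l)}{(k-l)^2}\,dl$. As $\eta\to0$ we have $\rho_\eta\to\rho$ and $J_\eta\to J$ in $L^1((1+k^2)^{-1}dk)$. The convergence also holds in $H^{1/2}_\loc$, because $G,K\in H^1_\loc$.

In \eqref{wron}, the terms with a factor $\eta$ or $\Im p(z)$ tend to $0$; to see this, move $|\p_k|$ onto the test function. Symmetrizing in $k$ and $l$, we also have
\[
2\pi\int\varphi\big(\rho_\eta|\p_k|J_\eta-J_\eta|\p_k|\rho_\eta\big)dk
=\iint\frac{(\varphi(k)-\varphi(l))\big(J_\eta(k)\rho_\eta(l)-\rho_\eta(k)J_\eta(l)\big)}{(k-l)^2}\,dk\,dl .
\]
Choose $R$ with $\operatorname{supp}\varphi\subset(-R+1,R-1)$. On $[-R,R]^2$ the absolute value of the last integrand is at most
\[
C\,|\rho_\eta(l)|\,\frac{|J_\eta(k)-J_\eta(l)|}{|k-l|}+C\,|J_\eta(l)|\,\frac{|\rho_\eta(k)-\rho_\eta(l)|}{|k-l|}.
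\]
So that part of the integral is a bounded bilinear form on $H^{1/2}(-R,R)$. The remaining part is a bounded bilinear form on $L^1((1+k^2)^{-1}dk)$. We may therefore pass to the limit, and the limiting integral converges absolutely. Thus \eqref{wron} becomes
\[
\int\varphi\,(p'\rho-J)\,dk=\iint\frac{(\varphi(k)-\varphi(l))\big(J(k)\rho(l)-\rho(k)J(l)\big)}{(k-l)^2}\,dk\,dl .
\]
With $J=v\rho$, this is \eqref{weak}. \qed

\section{Proof of Theorem \ref{prob} and Corollary \ref{semi}}\label{sec:prob}

\subsection{Proof of Theorem \ref{prob}}

We use the ergodic theorem, and the Furstenberg--Kesten theorem on the existence of $\gamma_a$, for countably many observables and parameters. So all the limits below hold on one event of probability one.

\medskip
\emph{Step 1: approximation.} Suppose that $A$ is bounded and compactly supported. Let $\tilde A$ range over functions with a common bound and with support in a fixed interval. Splitting according to the size of $\xi$ and using the ergodic theorem, we get for every integer $n$
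\begin{equation}\label{apprA}
\limsup_{\ep\to0}\|(A-\tilde A)\cdot\xi(\cdot/\ep)\|_2\le n\|A-\tilde A\|_2+C\big(\E|\xi(0)|^2\mathbf 1_{|\xi(0)|>n}\big)^{1/2}.
\end{equation}
If instead $\xi$ is bounded, the left side is at most $C\|A-\tilde A\|_2$ for all $\tilde A\in L^2$. In both cases $u_0^\ep$ is bounded in $L^2$. Moreover, at the cost of an arbitrarily small error in $L^2$, we can replace $A$ by a smooth function or by a step function, with compact support.

When $A$ is smooth and compactly supported, we can also replace $\xi$ by a truncated and mollified process, which is bounded with bounded derivative. The error is again small, by the ergodic theorem. Since $S'\in L^2_\loc$, the resulting family satisfies \eqref{energy}. So the data are tame. Under the additional assumptions at the end of the theorem, \eqref{energy} holds for $u_0^\ep$ itself, again by the ergodic theorem.

\medskip
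\emph{Step 2: frozen coefficients.} Fix $z\in\C_+$, $a\in\C^m$, $\theta\in\R$ and $R>0$. Let
\[
r^\ep=r\big[\mathbf 1_{[-R,R]}\,a\cdot\xi(\cdot/\ep),\,\theta\big].
\]
Let $|y|\le R$. Up to diagonal unitary factors, the transfer matrix from $0$ to $y$ is that of the stationary potential $a\cdot\xi$ from $0$ to $y/\ep$, at the spectral parameter $z-\theta$. By Remark \ref{space}, \eqref{pos} and the definition of $\gamma_a$,
\begin{equation}\label{frozen}
\int_0^y(\eta+2\Re r^\ep)\,dx\longrightarrow2y\,\gamma_a(z-\theta).
\end{equation}
Two properties of $\gamma_a$ follow. By Lemma \ref{lem:stab}, $\gamma_a(z-\theta)$ is continuous in $(a,\theta)$. By \eqref{pos} and $|r|\le|u|$, the function $\gamma_a-\eta/2$ is harmonic on $\C_+$ and takes values in $[0,C|a|]$.

Furthermore, $\gamma_a$ is even in $\eta$ and subharmonic on $\C$, since it is the decreasing limit of $2^{-n}\E\log\|T\|$ over the intervals $[0,2^n]$. So its values on $\R$ are its boundary values, and
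\begin{equation}\label{gam}
\gamma_a(z)-\frac\eta2=\frac1\pi\Po\big(\gamma_a|_\R\big)(z).
\end{equation}

\medskip
\emph{Step 3: conclusion.} Fix a bounded interval $I$ and a point $z\in\C_+$ with rational coordinates. Approximate $A$ as in Step 1, and $S'$ in $L^1(I)$, by step functions $A_n$ and $\theta_n$ with rational values and endpoints. We may assume that they also converge almost everywhere.

By Lemma \ref{lem:stab}, the limit on each step is the same as for frozen coefficients. So \eqref{frozen} gives
\[
\Re r\big[A_n\cdot\xi(\cdot/\ep),\theta_n\big]\longrightarrow\gamma_{A_n(x)}\big(z-\theta_n(x)\big)-\frac\eta2\quad\text{in }\mathcal D'(I).
\]
Now let $n\to\infty$. On the left we use Lemma \ref{lem:stab} and Step 1. On the right we use the continuity of $\gamma$ and the bound $C|A_n|$. By \eqref{gam}, we find that $\Re r[u_0^\ep]\to\Po\rho_0$ in $\mathcal D'$. These functions are harmonic in $z$ and uniformly bounded in $L^2$, so the convergence extends to every $z\in\C_+$. Thus $u_0^\ep$ has the profile $\rho_0$. The remaining assertions follow from Theorems \ref{main} and \ref{eos}. \qed

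\subsection{Proof of Corollary \ref{semi}}

Part (i) is Theorem \ref{prob} with $m=1$ and $\xi\equiv1$. In that case $\gamma_a(k)=\frac12\sqrt{(4|a|^2-k^2)_+}$.

For (ii) we use the Miura map. Put $f=q_0+c\ge1$. The interval $[1,\|f\|_\infty^{1/2}]$ is forward invariant for the equation
\[
Du+u^2=f .
\]
So the period map has a fixed point, and there is a periodic solution $u_0^\ep$ with values in this interval. Both $u_0^\ep$ and $Du_0^\ep$ are uniformly bounded, so (H2) holds.

For smooth periodic $g\ge1$ we have
\[
D(u_0^\ep-g)+(u_0^\ep+g)(u_0^\ep-g)=f-g^2-Dg .
\]
Multiplying by $u_0^\ep-g$ and integrating gives
\[
2\|u_0^\ep-g\|_2\le\|f-g^2\|_2+\ep\|\p_xg\|_2 .
\]
Hence $u_0^\ep\to\sqrt f$ in $L^2(\T)$. By Lemma \ref{lem:stab} and part (i), $u_0^\ep$ has the profile \eqref{wkb} with $A=\sqrt f$ and $S=0$.

Let $u^\ep$ be the real solution of the mKdV equation in \eqref{macro} with this datum. Then
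\[
q^\ep(t,x)=\big((u^\ep)^2+Du^\ep\big)(t,x-6ct)-c .
\]
For smooth data this is a direct computation. It extends to our data by the well-posedness of mKdV in $H^1(\T)$ and of KdV in $L^2(\T)$ \cite{B93}. The function $q^\ep(t)$ is bounded in $L^2$, and $Du^\ep(t)\to0$ in $\mathcal D'$. So the claim follows from Theorem \ref{main}(iii). \qed

\end{document}
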